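\documentclass[11pt,a4paper]{llncs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Absolutely Minimal Lipschitz Extensions between\\ Curved Spaces via Strong Nash Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An extension of a Lipschitz map is \emph{absolutely minimal} if no change on an open set lowers its Lipschitz constant on that set. We prove that such extensions exist on bounded open subsets of a proper Alexandrov space with any lower curvature bound, for maps into any proper CAT(0) space. For these spaces, this settles the question of Naor and Sheffield whether the Lang--Schroeder extension theorem has an absolutely minimal version. It also covers pairs of spaces, such as the hyperbolic and the Euclidean plane, for which Kirszbraun's theorem is false.

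The proof replaces the domain by a bottleneck game whose players are the points of a net. The lexicographical improvement property of Harks, Klimm and M\"ohring yields a strong Nash equilibrium, and we show that every limit of such equilibria is absolutely minimal.

As a further application, every homotopy class of maps from a closed Riemannian manifold to a closed manifold of nonpositive curvature contains an absolute minimizer of $\|du\|_{L^\infty}$.
\end{abstract}

\section{Introduction}
A Lipschitz map given on part of a metric space usually has many extensions with the least possible Lipschitz constant. That constant is decided in the most stretched region, and elsewhere an optimal extension may be arbitrarily wasteful. Aronsson~\cite{Aro} therefore asked for extensions that are optimal on every open set at once. They are called \emph{absolutely minimal Lipschitz extensions} (AMLE).

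AMLE are well understood for maps into the real line and into trees, where one can compare a map with distance functions. Naor and Sheffield~\cite{NS} asked which of the classical extension theorems have AMLE versions. Besides Kirszbraun's theorem, they named its generalizations to curved spaces by Valentine~\cite{Val} and by Lang and Schroeder~\cite{LS}. Curved spaces are also the setting of Thurston's best Lipschitz maps between hyperbolic surfaces~\cite{Thu}.

Absolute minimality resembles a notion from game theory. Regard each point as a player who chooses her image and pays the largest stretch around her. An open set is then a coalition, and an AMLE is a state in which no coalition can lower its bottleneck. Harks, Klimm and M\"ohring~\cite{HKM} showed how to find states that resist all coalitions in bottleneck games. A joint deviation that helps all participants decreases the sorted vector of costs lexicographically, so a lexicographic minimum is a \emph{strong Nash equilibrium} (SNE). They call this the \emph{lexicographical improvement property} (LIP).

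With a continuum of players there is no sorted vector to minimize, so we use finite games and pass to a limit. The difficulty is that a coalition which improves the limit need not improve any approximation. Its deviation has to be cut off near its boundary. This harms some players slightly, and in a lexicographic order a slight harm at a high level outweighs any gain below. Our main work is to overcome this under a lower curvature bound on the domain.

\subsection{Our Results}
Let $X$ be a proper geodesic space with curvature bounded below in the sense of Alexandrov, and let $Z$ be a proper CAT(0) space. Let $Y\subseteq X$ be non-empty and closed with bounded complement. We show that for every Lipschitz map $f:X\to Z$, the restriction $f|_Y$ has an AMLE (Theorem~\ref{thm:main}). Both spaces may be singular. For instance, $X$ may be the boundary of a convex polytope and $Z$ a locally finite Euclidean building.

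If $X$ has nonnegative curvature, our extension satisfies $\Lip(u,U)=\Lip(u,\partial U)$ for all non-empty open $U\subseteq X\setminus Y$. This is the AMLE version of the Lang--Schroeder theorem for curvature bound $0$. We also obtain the version for negative bounds, which contains Valentine's hyperbolic case (Corollary~\ref{cor:ls}).

Flat spaces are included, but our subject is the effect of curvature. In particular, we do not assume that Lipschitz constants can be preserved under extension, and in general they cannot. Map the vertices of an equilateral hyperbolic triangle of side $D$ isometrically into $\R^2$. The center is at distance $D/2+O(1)$ from each vertex, while its image is at distance at least $D/\sqrt3$ from the image of some vertex. So for large $D$ no extension is $1$-Lipschitz.

For Riemannian domains we prove absolute minimality in the stronger, local sense used in the calculus of variations in $L^\infty$ (Theorem~\ref{thm:local}). We also prove it for homotopy classes of maps into closed manifolds of nonpositive curvature (Theorem~\ref{thm:homotopy}). Thus between any two closed hyperbolic surfaces, every homotopy class contains a best Lipschitz map that is also best on every open subset.

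\subsection{Related Work}
For real-valued functions on Euclidean domains, Jensen~\cite{Jen} proved that the AMLE is unique. Crandall, Evans and Gariepy~\cite{CEG} characterized it by comparison with cones. Length spaces were treated by Juutinen~\cite{Juu} and by Peres et al.~\cite{PSSW}. Naor and Sheffield~\cite{NS} proved existence and uniqueness for maps from locally compact length spaces into metric trees. For more general pairs of spaces that admit extensions with the same constant, Hirn and Le Gruyer~\cite{HL} constructed quasi-AMLE, which satisfy the defining condition up to small errors. Moser~\cite{Mos} surveys the vector-valued problem and records that absolute minimizers are known to exist only in special cases. Carano, Katzourakis and Moser~\cite{CKM} obtained existence for a weaker notion that allows only compactly supported variations.

The work closest in method is that of Sheffield and Smart~\cite{SS}. They proved that an $\R^m$-valued map on part of a finite graph has a unique lexicographically minimal (``tight'') extension; see also~\cite{LP,BHNS}. Our Theorem~\ref{thm:lip} is the existence part of this result in the language of~\cite{HKM}, and we claim no novelty for it. Examples in~\cite{NS,SS} show that on a graph, stability against single vertices does not even give the least Lipschitz constant. These papers do not pass from graphs to the continuum for targets of dimension two or more.

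Best Lipschitz maps in a homotopy class have been studied by Thurston~\cite{Thu}, by Gu\'eritaud and Kassel~\cite{GK}, and by Daskalopoulos and Uhlenbeck~\cite{DU}. The main object there is the set of maximal stretch, whereas absolute minimality constrains the map at all levels of stretch.

We borrow several devices. Comparing two independent neighbors of a point is the computation behind the theorems of Kirszbraun and of Lang and Schroeder. The monotonicity of costs along steepest edges is the increasing slope property of~\cite{CEG,PSSW}. Our function $\Psi$ is a relative of the Fitzpatrick function, which Reich and Simons~\cite{RS} used for Lipschitz extension. The two final estimates are of Caccioppoli type.

\section{Preliminaries}
Throughout, $X$ is a proper geodesic space of curvature at least $-k$ in the sense of Alexandrov, where $k\ge0$; see~\cite{AKP}. Its distances are written $|xy|$, and geodesics are minimizing. The target $(Z,d)$ is a proper CAT(0) space. We fix a non-empty closed set $Y\subseteq X$ with bounded complement and a $\Lambda$-Lipschitz map $f:X\to Z$. Only $f|_Y$ matters. Every Lipschitz map on $Y$ is such a restriction if $k=0$~\cite{LS} or if $X$ has finite dimension~\cite{LSch}.

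We write $\Lip(u,A)$ for the Lipschitz constant of $u$ on $A$, and $Lu(x)=\inf_{r>0}\Lip(u,B(x,r))$. A continuous map with $Lu\le s$ at the interior points of a geodesic is $s$-Lipschitz on that geodesic.

\begin{definition}[AMLE \cite{NS}]
A Lipschitz map $u:X\to Z$ with $u=f$ on $Y$ is an \emph{AMLE} of $f|_Y$ if $\Lip(u,U)\le\Lip(v,U)$ for every open $U\subseteq X\setminus Y$ and every Lipschitz map $v:X\to Z$ that equals $u$ outside $U$.
\end{definition}

We use two standard facts about $Z$; see~\cite{Stu}. First, the distance between two geodesics parametrized proportionally on $[0,1]$ is a convex function. Second, if $z_0$ minimizes $H(z)=\sum_ip_i\,d(z,z_i)^2$ for a probability vector $p$, then
\begin{equation}\label{eq:var}
H(z)\ge H(z_0)+d(z,z_0)^2\qquad\text{for all }z\in Z.
\end{equation}

The curvature of $X$ enters only through the next lemma. Given a base point $x\in X$, put
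\[
\langle y,z\rangle=\tfrac12\bigl(|xy|^2+|xz|^2-|yz|^2\bigr),\qquad K(y,z)=\langle y,z\rangle+k\,|xy|^2|xz|^2,
\]
and extend $K$ bilinearly to finitely supported measures. The triangle inequality gives $|\langle y,z\rangle|\le|xy|\,|xz|$.

\begin{lemma}\label{lem:K}
For all finitely supported nonnegative measures $\mu,\nu$ on $X$, we have $K(\mu,\mu)\ge0$ and $K(\mu,\nu)\ge-\sqrt{K(\mu,\mu)K(\nu,\nu)}$.
\end{lemma}
This is a form of an inequality of Lang and Schroeder. We derive it in the appendix.

\begin{definition}[SNE and LIP \cite{Aum,HKM}]
In a cost minimization game, an \emph{improving move} is a change of strategies by a non-empty set of players that strictly lowers the cost of each of them. A profile without improving moves is a \emph{strong Nash equilibrium}. The game has the \emph{LIP} for a function $\phi$ from profiles to $\R_+^q$ if every improving move makes $\phi$, sorted in non-increasing order, lexicographically smaller.
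\end{definition}

\section{Extension Games}
Fix a scale $0<h\le1/200$. Choose a locally finite set $P\subseteq X$ such that every point of $X$ is within $h^7$ of $P$ and every point of $Y$ is within $h^7$ of $P\cap Y$. Two points $x,y\in P$ are \emph{neighbors} if $0<|xy|\le4h$. For $u:P\to Z$ and neighbors $x,y$, define
\[
c_{xy}(u)=\frac{d(u(x),u(y))^2}{\varphi(|xy|)},\qquad \varphi(r)=r^2\Bigl(1+\frac{r^4}{h^4}\Bigr),\qquad \pi_x(u)=\max_y c_{xy}(u).
\]
So $c_{xy}$ is a squared slope, discounted for long pairs. The discount smooths out the cutoff at distance $4h$, which we need for Theorem~\ref{thm:drift}.

\begin{definition}[Extension game]
The game $G_h$ has the finite player set $N=P\setminus Y$. Each player chooses a point of $Z$, so a profile is a map $u:P\to Z$ with $u=f$ on $P\cap Y$. The set $F$ of \emph{facilities} consists of the pairs $e=\{x,y\}$ of neighbors that contain a player. We write $|e|=|xy|$. Player $x$ has the private cost $\pi_x(u)$.
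\end{definition}

\begin{lemma}\label{lem:chain}
Let $x,y\in P$, and suppose that $\pi_z(u)\le\lambda^2$ for all $z\in P$ within distance $h$ of some geodesic from $x$ to $y$. Then $d(u(x),u(y))\le(1+h)\lambda|xy|$.
\end{lemma}
The proof is in the appendix.

Unlike in the bottleneck congestion games of~\cite{HKM}, the cost of a facility depends on what its users choose and not on who they are. However, it changes only when one of its users moves, and this suffices for their argument.

\begin{theorem}\label{thm:lip}
The game $G_h$ has the LIP for $\phi=(c_e)_{e\in F}$, and it has an SNE.
\end{theorem}
\begin{proof}
Consider an improving move of a coalition $S$, and let $\theta$ be the highest private cost in $S$ before the move. The facilities that meet $S$ have maximal cost $\theta$ before the move and costs below $\theta$ after it. All other facilities keep their costs. This proves the LIP.

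The profile $f|_P$ has all costs at most $\Lambda^2$. Profiles with this property are $2\Lambda$-Lipschitz by Lemma~\ref{lem:chain}, so they form a compact set. The entries of the sorted vector are continuous. Minimizing them one after another gives a lexicographic minimum, which is an SNE by the LIP.
\qed\end{proof}

\section{Properties of SNE in Extension Games}
We derive two properties of equilibria. The first reflects the curvature of the target and the second that of the domain. Both are proved in the appendix.

\subsection{Stresses}
A coalition that cannot lower its bottleneck is held in place by a system of tensions on its most expensive facilities.

\begin{theorem}\label{thm:stress}
Let $u$ be an SNE of $G_h$, let $\emptyset\ne W\subseteq N$, and let $\theta=\max_{x\in W}\pi_x(u)$. There are weights $\omega_e\ge0$, not all zero and supported on facilities that meet $W$ and have cost $\theta$, such that $u$ minimizes
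\begin{equation}\label{eq:energy}
\sum_{\{x,y\}\in F}\omega_{xy}\,d(u'(x),u'(y))^2
\end{equation}
among the profiles $u'$ that equal $u$ outside $W$.
\end{theorem}
We call $\omega$ a \emph{stress} for $W$. Taking $W=N$ and $u'=f|_P$ shows that every SNE has all costs at most $\Lambda^2$. Hence every SNE is $(1+h)\Lambda$-Lipschitz on $P$.

\begin{definition}[Balanced neighbor]
A random neighbor $\xi$ of a player $x$ is \emph{balanced} if $c_{x\xi}=\pi_x$ always holds and
\begin{equation}\label{eq:bal}
\E\, d(z,u(\xi))^2\ge d(z,u(x))^2+\pi_x\,\E\,\varphi(|x\xi|)\qquad\text{for all }z\in Z.
\end{equation}
\end{definition}
Let $\omega$ be a stress for $W$ and let $x\in W$ have $\sum_y\omega_{xy}>0$. Then the neighbor chosen with probabilities proportional to $\omega_{xy}$ is balanced. To see this, vary only $u(x)$ in~\eqref{eq:energy} and apply~\eqref{eq:var}. Taking $W=\{x\}$ shows that in an SNE every player with positive cost has a balanced neighbor. Note that $\pi_\xi\ge c_{x\xi}=\pi_x$.

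\subsection{Drift}
Inequality~\eqref{eq:bal} says that a step from $x$ to $\xi$ has no drift in the target. We show that it also has little drift in the domain, unless the private cost increases.

\begin{theorem}\label{thm:drift}
Let $\xi$ be a balanced neighbor of a player $x$ with $\pi_x>0$. Put $\delta(y)=\pi_y/\pi_x-1$, and suppose that $\delta(\xi)\le1$ always holds. Let $\sigma=\E|x\xi|^2$ and $\bar\delta=\E\,\delta(\xi)$. Then every $b\in X$ with $|xb|\le1$ satisfies
\[
\E|\xi b|^2\le|xb|^2+\sigma+C_0\,|xb|\Bigl(\sigma+\sqrt{\sigma\bar\delta}\,\Bigr),
\]
where $C_0$ depends only on $k$.
\end{theorem}

\section{Limits of Strong Nash Equilibria}
Let $h_j\to0$, and let $u_j:P_j\to Z$ be an SNE of $G_{h_j}$. The maps $u_j$ are $(1+h_j)\Lambda$-Lipschitz and equal $f$ outside a fixed bounded set. By the Arzel\`a--Ascoli argument, a subsequence converges to a $\Lambda$-Lipschitz map $u:X\to Z$ with $u=f$ on $Y$, in the sense that $\sup_{P_j}d(u_j,u)\to0$.

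\begin{theorem}\label{thm:main}
Every such limit $u$ is an AMLE of $f|_Y$. In particular, $f|_Y$ has an AMLE.
\end{theorem}
The proof is in the appendix, and we outline it here. Suppose that $v$ improves on $u$. We measure the discrepancy between $u_j$ and $v$ by a function $\Psi$ comparable to $d(u_j,v)^2$, and cut the region where $u\ne v$ into dyadic shells according to the value of $\Psi$.

Where $\Psi$ is small, the curvature of $X$ is barely felt, and Theorem~\ref{thm:drift} shows that $\Psi$ increases on average along balanced steps, up to the error $\bar\delta$. It follows that the highest private cost is attained beyond all the shells, where $\Psi$ is large, so we can work with a stress at exactly that level. On the stress the error vanishes, and the mass of each shell controls the mass of all shells with smaller $\Psi$. Letting a coalition move towards $v$ shows that it also controls the mass at larger $\Psi$. Thus every shell carries a fixed fraction of the total mass, which is impossible if there are many shells.

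The theorem of Lang and Schroeder~\cite{LS} states, for $\kappa\le0$, that a $1$-Lipschitz map from a subset of a space of curvature at least $\kappa$ into a complete CAT($\kappa$) space has a $1$-Lipschitz extension to the whole space. By rescaling the domain, the same holds for every constant $s\ge1$, and for every $s\ge0$ if $\kappa=0$.

\begin{corollary}\label{cor:ls}
Let $\kappa\le0$, let $X$ have curvature at least $\kappa$, and let $Z$ be CAT($\kappa$). Every Lipschitz map $Y\to Z$ has an extension $u$ such that, for all non-empty open $U\subseteq X\setminus Y$,
\[
\Lip(u,U)=\Lip(u,\partial U)\ \text{ if }\kappa=0,\qquad \Lip(u,U)\le\max\{1,\Lip(u,\partial U)\}\ \text{ if }\kappa<0.
\]
\end{corollary}
\begin{proof}
The Lang--Schroeder theorem provides a Lipschitz extension $f$. Let $u$ be an AMLE of $f|_Y$, and compare it on $U$ with a Lang--Schroeder extension of $u|_{\partial U}$. The inequality $\Lip(u,\partial U)\le\Lip(u,U)$ holds by continuity.
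\qed\end{proof}

\section{Extensions}
The method gives two further results, both proved in the appendix. The first replaces the Lipschitz constant on $U$ by the supremum of the local constants. These can differ when $U$ is not convex, and the local form of absolute minimality is the stronger one.

\begin{theorem}\label{thm:local}
Suppose that $X$ is a complete Riemannian manifold with sectional curvature bounded below. Then every limit $u$ in Theorem~\ref{thm:main} satisfies $\sup_ULu\le\sup_ULv$ for every open $U\subseteq X\setminus Y$ and every Lipschitz map $v$ that equals $u$ outside $U$.
\end{theorem}

The second prescribes a homotopy class in place of boundary values. For maps between manifolds, $\sup_ULu$ equals $\|du\|_{L^\infty(U)}$, where $du$ is measured in the operator norm.

\begin{theorem}\label{thm:homotopy}
Let $M$ and $M'$ be closed connected Riemannian manifolds, and let $M'$ have nonpositive sectional curvature. Every homotopy class of maps $M\to M'$ contains a Lipschitz map $u$ such that
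\[
\|du\|_{L^\infty(U)}\le\|dv\|_{L^\infty(U)}
\]
for every open $U\subseteq M$ and every Lipschitz map $v$ homotopic to $u$ relative to $M\setminus U$.
\end{theorem}

We do not treat spaces that are not proper, unbounded sets $X\setminus Y$, or positively curved targets. In particular, the case $\kappa>0$ of the Lang--Schroeder theorem is not covered. We also make no claim that our limits are unique, or tight in the sense of~\cite{SS}.

\appendix
\section*{Appendix}

\subsection*{Proof of Lemma~\ref{lem:K}}
\begin{proof}
The point $x$ contributes nothing to $K$. Join $x$ by a geodesic to each other point in the support of $\mu$, and let $\alpha_{yz}$ be the angles between these geodesics. Lang and Schroeder~\cite{LS} proved that, in a space with curvature bounded below, $\sum_{y,z}\lambda_y\lambda_z\cos\alpha_{yz}\ge0$ for all $\lambda_y\ge0$. So for the first claim it suffices to show $K(y,z)\ge|xy|\,|xz|\cos\alpha_{yz}$.

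Let $a=|xy|\le b=|xz|$. By hinge comparison, $|yz|$ is at most the third side of the hinge with the same sides and angle in the plane of curvature $-k$. In that plane, move along the side of length $a$ and consider the squared distance $r^2$ to the far end of the other side. It starts at $b^2$ with derivative $-2b\cos\alpha_{yz}$. Its second derivative is at most $2\sqrt k\,r\coth(\sqrt k\,r)\le2(1+kr^2/3)$, and $r\le2b$. Hence
\[
|yz|^2\le a^2+b^2-2ab\cos\alpha_{yz}+\tfrac43ka^2b^2,
\]
as required. The second claim follows from $K(\mu+\tau\nu,\mu+\tau\nu)\ge0$ for all $\tau\ge0$.
\qed\end{proof}

\subsection*{Proof of Lemma~\ref{lem:chain}}
\begin{proof}
If $|xy|\le h^2$, use $\sqrt{\varphi(|xy|)}\le(1+h)|xy|$. Otherwise, cut the geodesic into equal pieces of length $\rho\in[h^2/2,h^2]$, and replace each interior division point by a point of $P$ within $h^7$. Consecutive points are at a distance $r\le\rho(1+4h^5)\le2h^2$. Thus $\sqrt{\varphi(r)}\le\rho(1+4h^5)(1+8h^4)\le(1+h)\rho$. Summing along the chain proves the claim.
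\qed\end{proof}

\subsection*{Proof of Theorem~\ref{thm:stress}}
\begin{proof}
Let $F_W$ be the set of facilities that meet $W$. All profiles $u'$ in this proof equal $u$ outside $W$.

We first show that no $u'$ has $c_e(u')<\theta$ for all $e\in F_W$. Suppose that one does. Let $S=\{x\in W:\pi_x(u)=\theta\}$, and move each $x\in S$ a fraction $\tau>0$ of the way along the geodesic from $u(x)$ to $u'(x)$. If $e$ meets $S$ and has cost $\theta$, then each of its endpoints lies in $S$ or outside $W$. By convexity its cost drops below $\theta$. The other facilities that meet $S$ have costs below $\theta$, and this remains so for small $\tau$. Thus $S$ has an improving move, a contradiction.

The set of $a\in\R^{F_W}$ for which some $u'$ satisfies $c_e(u')\le a_e$ for all $e$ is convex, because the costs are convex along geodesics. We have shown that it misses the open convex set $\{a:a_e<\theta\text{ for all }e\}$. Separating the two sets gives a probability vector $\lambda$ with $\sum_e\lambda_ec_e(u')\ge\theta$ for all $u'$. Since $c_e(u)\le\theta$ on $F_W$, equality holds for $u'=u$, and $\lambda$ is supported on facilities of cost $\theta$. Put $\omega_e=\lambda_e/\varphi(|e|)$.
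\qed\end{proof}

\subsection*{Proof of Theorem~\ref{thm:drift}}
\begin{proof}
Let $p$ be the law of $\xi$, and put $\gamma(y)=|xy|^4/h^4$. We first show that every $y$ in the support of $p$ satisfies
\begin{equation}\label{eq:gamma}
\gamma(y)\le2\delta(y)+|xy|^2,\qquad\gamma(y)\le2,\qquad|xy|\le2h.
\end{equation}
Write $r=|xy|$, $\gamma=\gamma(y)$ and $\delta=\delta(y)$. If $r\le h^2$, then $\gamma\le r^2$ and we are done. Otherwise $\gamma\ge h^4$, so $\varepsilon=2h^7/r$ is at most $2h^5\le\min\{\gamma,1\}/100$. Choose $z\in P$ within $h^7$ of a midpoint of $x$ and $y$. Its distance from each of them is at most $(1+\varepsilon)r/2$. Since $\pi_x\le\pi_y$, the triangle inequality in $Z$ gives
\[
\pi_x\varphi(r)=d(u(x),u(y))^2\le4\pi_y\,\varphi\bigl((1+\varepsilon)r/2\bigr).
\]
Dividing by $\pi_xr^2$ and using $\delta\le1$, we get
\[
1+\gamma\le(1+\delta)(1+\varepsilon)^2+(1+\delta)(1+\varepsilon)^6\,\frac{\gamma}{16}\le1+\delta+\frac{\gamma}{20}+\frac{\gamma}{7}.
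\]
Hence $\gamma\le2\delta\le2$, which proves~\eqref{eq:gamma}.

Let $\xi'$ be an independent copy of $\xi$. Write $A=|x\xi|^2$, $B=|x\xi'|^2$ and $c=\langle\xi,\xi'\rangle$, and let $\gamma,\gamma',\delta,\delta'$ be the values at $\xi$ and $\xi'$. Then $|\xi\xi'|^2=A+B-2c$ and $c^2\le AB$. Expanding the cube gives
\[
(A+B-2c)^3\le A^3+B^3-6(A^2+B^2)c+25AB(A+B),
\]
and therefore
\begin{equation}\label{eq:phi}
\varphi(|\xi\xi'|)\le\varphi(|x\xi|)+\varphi(|x\xi'|)-2c-6(\gamma+\gamma')c+25(\gamma B+\gamma'A).
\end{equation}
By~\eqref{eq:gamma}, the points $\xi$ and $\xi'$ are equal or neighbors, and $\varphi(|\xi\xi'|)\le132\max\{A,B\}$. Consequently,
\begin{equation}\label{eq:upper}
\frac{d(u(\xi),u(\xi'))^2}{\pi_x}\le\bigl(1+\min\{\delta,\delta'\}\bigr)\varphi(|\xi\xi'|)\le\varphi(|\xi\xi'|)+132(\delta'A+\delta B).
\end{equation}
On the other hand, \eqref{eq:bal} with $z=u(\xi')$ gives $\E\,d(u(\xi),u(\xi'))^2\ge2\pi_x\E\,\varphi(|x\xi|)$. Combining this with~\eqref{eq:phi} and~\eqref{eq:upper}, and writing $\bar\gamma=\E\gamma$, we obtain
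\begin{equation}\label{eq:mean}
2\,\E c+12\,\E[\gamma c]\le50\,\sigma\bar\gamma+264\,\sigma\bar\delta.
\end{equation}

Put $\beta=\sqrt{K(p,p)}$ and $\beta_1=\sqrt{K(\gamma p,\gamma p)}$. Then $\E c=\beta^2-k\sigma^2$. Lemma~\ref{lem:K} and $\gamma\le2$ give $\E[\gamma c]\ge-\beta\beta_1-2k\sigma^2$. By the Cauchy--Schwarz inequality,
\[
\beta_1^2\le\bigl(\E[\gamma\sqrt A]\bigr)^2+k\bigl(\E[\gamma A]\bigr)^2\le2\sigma\bar\gamma+4k\sigma^2.
\]
We insert these bounds into~\eqref{eq:mean} and use $12\beta\beta_1\le\beta^2+36\beta_1^2$. This yields
\[
\beta^2\le122\,\sigma\bar\gamma+170\,k\sigma^2+264\,\sigma\bar\delta.
\]
Since $\bar\gamma\le2\bar\delta+\sigma$ by~\eqref{eq:gamma}, we have $\beta\le C(\sigma+\sqrt{\sigma\bar\delta})$ with $C$ depending only on $k$.

Finally, let $|xb|\le1$. Then $K(b,b)\le(1+k)|xb|^2$, and Lemma~\ref{lem:K} gives
\[
\E|\xi b|^2-|xb|^2=\sigma-2K(b,p)+2k|xb|^2\sigma\le\sigma+2\sqrt{1+k}\,|xb|\,\beta+2k|xb|\,\sigma.
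\]
The theorem follows.
\qed\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
\begin{proof}
We write $\pi_x$ for $\pi_x(u_j)$ when $j$ is clear. For $x\in X$, let $\ell(x)$ be the supremum of $\limsup_j\sqrt{\pi_{x_j}(u_j)}$ over all sequences $x_j\in P_j$ that tend to $x$. For compact $Q\subseteq X$ we then have
\begin{equation}\label{eq:ell}
\limsup_j\max_{x\in P_j\cap Q}\pi_x\le\sup_Q\ell^2.
\end{equation}
If $\lambda>\ell(x)$, then $\pi\le\lambda^2$ on a fixed ball around $x$ for all large $j$. So $Lu\le\ell$ by Lemma~\ref{lem:chain}.

Suppose that $v$ equals $u$ outside an open set $U\subseteq X\setminus Y$ and that $s_0:=\Lip(v,U)<\Lip(u,U)$. Put
\[
V=\{u\ne v\},\qquad T=\sup_V\ell.
\]
We claim that $T>s_0$. Otherwise $Lu\le s_0$ on $V$. Take a geodesic between two points of $U$. If it stays in $V$, then $u$ is $s_0$-Lipschitz on it. If not, split it at its first and last point outside $V$. These two points lie in $\overline U$, and $u=v$ at both, while $u$ is $s_0$-Lipschitz on the two end pieces. In either case the endpoints are stretched by at most $s_0$. Thus $\Lip(u,U)\le s_0$, a contradiction.

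Fix $s_0<s<t<t_1<T$ with $sT<t^2$, and put $g=t_1^2-t^2$. The letters $A$, $B$ and $C$ now denote positive constants that depend only on $k,\Lambda,s,t,t_1$. The value of $C$ may change from line to line.

\medskip\noindent\emph{Step 1: Measuring the discrepancy.}
For $x\in P_j\cap V$, define $w_j(x)=d(u_j(x),v(x))$ and
\[
q(x,b)=d(u_j(x),v(b))^2-t^2|xb|^2,\qquad\Psi(x)=\max_{b\in\overline V}q(x,b).
\]
Let $b_x$ be a maximizer. The choice $b=x$ shows $\Psi(x)\ge w_j(x)^2\ge0$. Hence
\[
t|xb_x|\le d(u_j(x),v(b_x))\le w_j(x)+s|xb_x|,
\]
and so
\begin{equation}\label{eq:psi1}
w_j(x)^2\le\Psi(x)\le Cw_j(x)^2,\qquad|xb_x|+d(u_j(x),v(b_x))\le C\sqrt{\Psi(x)}.
\end{equation}
By definition we also have
\begin{equation}\label{eq:psi2}
\Psi(y)\ge q(y,b_x)\qquad\text{for every neighbor $y\in V$ of $x$.}
\end{equation}

We now choose parameters in terms of the constants $A$ and $B$ found in Steps 2 and 4, which do not depend on these choices. Fix $D\ge\max\{1,2A\}$ and an integer $n>2B+1$. Fix $\eta>0$ with $(1+\eta)^{2D}\le4/3$ and $T^2/(1+\eta)>t_1^2$. Pick $x^*\in V$ with $\ell(x^*)^2>T^2/(1+\eta)$, and let $0<a_0<d(u(x^*),v(x^*))^2$ be sufficiently small. For $0\le i\le n+2$, put
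\[
a_i=2^{-i}a_0,\qquad W_i=\{x\in P_j\cap V:\Psi(x)>a_i\}.
\]
From here on $j$ is large. By~\eqref{eq:psi1} and uniform convergence, the points of $W_{n+2}$ and their neighbors lie in a fixed compact subset of $V$. So they are players, and by~\eqref{eq:ell} their costs are at most $(1+\eta)T^2$. After passing to a subsequence, $W_0$ contains a point near $x^*$ of cost at least $T^2/(1+\eta)$.

Let $x\in W_{n+2}$, and let $y$ be a neighbor with $\min\{\Psi(x),\Psi(y)\}\le a_0$. Since $w_j(x)-w_j(y)=o(1)$, the values $\Psi(x)$ and $\Psi(y)$ are within a factor $C$ of each other. Apply~\eqref{eq:psi2} at the point with the larger value. Using~\eqref{eq:psi1}, the $2\Lambda$-Lipschitz bound on $u_j$, and $|xy|\le4h_j\le\sqrt{a_{n+2}}$, we get
\begin{equation}\label{eq:psi3}
|\Psi(x)-\Psi(y)|\le C\sqrt{\Psi(x)}\,|xy|=o(1).
\end{equation}

\medskip\noindent\emph{Step 2: Balanced steps increase $\Psi$.}
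Let $x\in W_{n+2}\setminus W_0$ have $\pi_x\ge T^2/(1+\eta)$, and let $\xi$ be a balanced neighbor. Then $\delta(\xi)\le(1+\eta)^2-1\le1$, and $|xb_x|\le1$ for small $a_0$. We combine~\eqref{eq:psi2}, inequality~\eqref{eq:bal} with $z=v(b_x)$, and Theorem~\ref{thm:drift}. As $\pi_x\ge t_1^2$ and $\varphi(r)\ge r^2$, this gives
\[
\E\Psi(\xi)-\Psi(x)\ge g\sigma-C\sqrt{\Psi(x)}\Bigl(\sigma+\sqrt{\sigma\bar\delta}\,\Bigr).
\]
For small $a_0$ we have $C\sqrt{\Psi(x)}\le g/4$. Moreover, $C\sqrt{\Psi(x)\sigma\bar\delta}\le g\sigma/4+C^2\Psi(x)\bar\delta/g$. With $A=C^2/g$ we obtain
\begin{equation}\label{eq:sub}
\E\Psi(\xi)-\Psi(x)\ge\frac g2\,\sigma-A\,\Psi(x)\,\bar\delta.
\end{equation}

\medskip\noindent\emph{Step 3: The highest cost is attained in $W_0$.}
Let $\theta=\max_{W_{n+1}}\pi$, so that $\theta\ge T^2/(1+\eta)$. Let $x$ maximize $\Psi(x)\pi_x^D$ over $R=\{y\in W_{n+2}:\pi_y\ge\theta\}$. Comparison with a point of $W_{n+1}$ of cost $\theta$ gives
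\[
\Psi(x)>(1+\eta)^{-2D}a_{n+1}\ge\tfrac32a_{n+2}.
\]
Suppose that $x\notin W_0$, and let $\xi$ be a balanced neighbor of $x$. Then $\xi\in W_{n+2}$ by~\eqref{eq:psi3}, and $\pi_\xi\ge\pi_x$, so $\xi\in R$. Also $1+D\delta(\xi)\le(1+\delta(\xi))^D\le4/3$. The maximality of $x$ now yields
\[
\Psi(\xi)\le\Psi(x)(1+\delta(\xi))^{-D}\le\Psi(x)\bigl(1-\tfrac D2\delta(\xi)\bigr).
\]
Since $D\ge2A$ and $\sigma>0$, this contradicts~\eqref{eq:sub}. Hence $x\in W_0$, and therefore
\[
\max_{W_0}\pi=\max_{W_n}\pi=\max_{W_{n+1}}\pi=\theta.
\]

\medskip\noindent\emph{Step 4: Two estimates for a stress.}
Let $\omega$ be a stress for $W_n$. Define the shells $S_0=W_0$ and $S_i=W_i\setminus W_{i-1}$ for $1\le i\le n$, and the masses
\[
m(x)=\sum_y\omega_{xy}|xy|^2,\qquad m_i=\sum_{x\in S_i}m(x).
\]
The total mass $m_0+\dots+m_n$ is positive. We claim that, for $1\le i\le n$,
\begin{equation}\label{eq:two}
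\sum_{l=i+1}^nm_l\le Bm_i\qquad\text{and}\qquad\sum_{l=0}^{i-1}m_l\le Bm_i.
\end{equation}

Let $\chi$ equal $0$ on $(-\infty,5/4]$ and $1$ on $[7/4,\infty)$, and be linear in between. Put $\psi=\chi(\Psi/a_i)$ on $P_j\cap V$ and $\psi=0$ elsewhere. Then $\psi=1$ on $W_{i-1}$ and $\psi=0$ outside $W_i$. If $x,y$ are neighbors with $\psi(x)\ne\psi(y)$, then~\eqref{eq:psi3} shows that both lie in $S_i$. In that case \eqref{eq:psi1} and~\eqref{eq:psi3} give
\begin{equation}\label{eq:cut}
|\psi(x)-\psi(y)|\le\frac{C|xy|}{\sqrt{a_i}},\qquad|\Psi(x)-\Psi(y)|\le C\sqrt{a_i}\,|xy|,\qquad w_j(y)\le\sqrt{2a_i}.
\end{equation}

For the first inequality in~\eqref{eq:two}, let $x\in W_n\setminus W_0$ have $m(x)>0$. Then $\pi_x=\theta$, and the stress defines a balanced neighbor of $x$. This neighbor lies in $W_{n+1}$ by~\eqref{eq:psi3}, so its cost is exactly $\theta$. Thus $\bar\delta=0$, and~\eqref{eq:sub} becomes
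\[
\sum_y\omega_{xy}\bigl(\Psi(y)-\Psi(x)\bigr)\ge\frac g2\,m(x).
\]
This also holds trivially if $m(x)=0$. Let $\zeta=1-\psi$ on $W_n$ and $\zeta=0$ elsewhere. Then $\zeta=0$ on $W_0$, and $\zeta=1$ on $S_{i+1},\dots,S_n$. Multiplying by $\zeta(x)$ and summing over $x$, we find
\[
\frac g2\sum_{l=i+1}^nm_l\le\sum_{\{x,y\}}\omega_{xy}\bigl(\zeta(x)-\zeta(y)\bigr)\bigl(\Psi(y)-\Psi(x)\bigr).
\]
A pair with $x\in W_n$ and $y\notin W_n$ has $\Psi(y)<\Psi(x)$, so its term is not positive. A pair inside $W_n$ contributes only if it lies in $S_i$, and then at most $C\omega_{xy}|xy|^2$ by~\eqref{eq:cut}. So the right-hand side is at most $Cm_i$.

For the second inequality, we let a coalition move towards $v$. For $\tau\in[0,1]$, let $u^\tau(x)$ be the point at the fraction $\tau\psi(x)$ of the geodesic from $u_j(x)$ to $v(x)$. This profile equals $u_j$ outside $W_n$. Let $e=\{x,y\}$ have $\omega_e>0$ and $\psi_e:=\psi(x)\ge\psi(y)$. Its image length $d_e=d(u_j(x),u_j(y))$ satisfies $t_1|e|\le d_e\le2\Lambda|e|$, while $d(v(x),v(y))\le s|e|$. By convexity and~\eqref{eq:cut},
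\begin{align*}
d(u^\tau(x),u^\tau(y))&\le(1-\tau\psi_e)d_e+\tau\psi_es|e|+\tau\bigl(\psi(x)-\psi(y)\bigr)w_j(y)\\
&\le d_e-\tau(t_1-s)\psi_e|e|+C\tau|e|\,\mathbf 1_{e\subseteq S_i}.
\end{align*}
We square, multiply by $\omega_e$ and sum. Since $u_j$ minimizes~\eqref{eq:energy}, the coefficient of $\tau$ in the resulting upper bound is nonnegative. Therefore
\[
t_1(t_1-s)\sum_e\omega_e\psi_e|e|^2\le C\sum_{e\subseteq S_i}\omega_e|e|^2\le Cm_i.
\]
As $\psi=1$ on $W_{i-1}$, we have $\sum_{l<i}m_l\le2\sum_e\omega_e\psi_e|e|^2$. This proves~\eqref{eq:two}.

\medskip\noindent\emph{Step 5: Conclusion.}
By~\eqref{eq:two}, each of the shells $S_1,\dots,S_n$ carries at least the fraction $1/(2B+1)$ of the total mass. The total mass is positive and $n>2B+1$, so this is impossible.
\qed\end{proof}

\subsection*{Proof of Theorem~\ref{thm:local}}
\begin{proof}
Suppose that $s_0:=\sup_ULv<Lu(x_0)$ for some $x_0\in U$. Define $V$ and $T$ as before. The splitting argument, applied in a small convex ball around $x_0$, shows that $T>s_0$. Choose $s,t,t_1$ as before.

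The previous proof used the Lipschitz bound on $v$ in two places. In Step 4 it was applied to neighbors in a fixed compact subset of $V$. For large $j$ these are joined by a geodesic in $V$, so the bound still holds. In Step 1 it was used for~\eqref{eq:psi1}, and here we change the definition of $\Psi$.

Call $b\in X$ \emph{visible} from $x$ if $v$ is $s_0$-Lipschitz on some geodesic from $x$ to $b$. The visible points form a closed set that contains $x$, and $q(x,b)<0$ for distant visible $b$. Let $\Psi(x)$ be the maximum of $q(x,b)$ over the visible points. Then~\eqref{eq:psi1} holds as before.

It remains to prove~\eqref{eq:psi2}. It was used only for large $j$ and at points with $a_{n+2}/C\le\Psi(x)\le Ca_0$. Such points and their neighbors have distance at least some fixed $c>0$ from $X\setminus V$. Let $b=b_x$, and let $y$ be a neighbor of $x$. For small $a_0$, the points $x$ and $y$ lie in a small convex ball around $b$ on which $\exp_b^{-1}$ is $2$-bi-Lipschitz.

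If the geodesic from $y$ to $b$ lies in $V$, then $b$ is visible from $y$ and we are done. Otherwise, let $z$ be its first point outside $V$. Then $z$ is visible from $y$, $u(z)=v(z)$, and $|yb|\ge|yz|\ge c$. Write $|bz|=\lambda|by|$, and let $z'$ be the point on the geodesic from $b$ to $x$ with $|bz'|=\lambda|bx|$. Then $|zz'|\le4\lambda|xy|=o(1)\,|bz|$. Since $b$ is visible from $x$,
\[
d(v(z),v(b))\le s_0|bz'|+\Lip(v,X)\,|zz'|\le s|bz|.
\]
Since $Lu\le T$ on $V$, $|yz|\ge c$ and $sT<t^2$, we also have
\[
\rho:=d(u_j(y),v(z))\le T|yz|+o(1)\le\frac{t^2}{s}\,|yz|.
\]
Consequently,
\begin{align*}
q(y,b)&\le(\rho+s|bz|)^2-t^2(|yz|+|bz|)^2\\
&=q(y,z)+2|bz|\bigl(s\rho-t^2|yz|\bigr)-(t^2-s^2)|bz|^2\le q(y,z)\le\Psi(y).
\end{align*}
This is~\eqref{eq:psi2}, and the rest of the proof is unchanged.
\qed\end{proof}

\subsection*{Proof of Theorem~\ref{thm:homotopy}}
\begin{proof}
Let $X$ and $Z$ be the universal covers of $M$ and $M'$, with deck groups $\Gamma$ and $\Gamma'$. Then $X$ has curvature bounded below, and $Z$ is a proper CAT(0) space. Lift a smooth map in the given class to a $\Lambda$-Lipschitz map $f:X\to Z$. It is equivariant under a homomorphism $\rho:\Gamma\to\Gamma'$. Every continuous $\rho$-equivariant map descends to a map in the given class, by the geodesic homotopy to $f$.

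We define the extension game with $Y=\emptyset$. Take $h$ so small that balls of radius $10h$ in $X$ project injectively to $M$. Let $P$ be the preimage of a finite $h^7$-dense subset of $M$. Profiles are $\rho$-equivariant maps $P\to Z$. Players and facilities are the $\Gamma$-orbits of points and of pairs of neighbors, and there are finitely many of each. Costs are $\Gamma$-invariant. A point and its neighbors lie in distinct orbits, so a single player can vary her value while her neighbors keep theirs. Hence the LIP, Lemma~\ref{lem:chain} and Theorems~\ref{thm:stress} and~\ref{thm:drift} hold with the same proofs, with sums over facilities taken over orbits.

The assumption $Y\ne\emptyset$ was needed only for compactness, to obtain a lexicographic minimum and a convergent subsequence. We replace it as follows. Let $u_i$ be equivariant $2\Lambda$-Lipschitz profiles, possibly on different nets, and let $x_i$ be net points in a fixed bounded set. Choose $g_i\in\Gamma'$ such that the points $g_iu_i(x_i)$ stay bounded. For each $\gamma$ in a finite generating set of $\Gamma$, the element $g_i\rho(\gamma)g_i^{-1}$ moves $g_iu_i(x_i)$ by a bounded distance. So it takes finitely many values, and after passing to a subsequence it does not depend on $i$. Then $g_1^{-1}g_i$ commutes with $\rho(\Gamma)$. Replacing $u_i$ by $g_1^{-1}g_iu_i$ preserves equivariance, all costs and the property of being an SNE. The new sequence is bounded at $x_i$, so it has a convergent subsequence. We thus obtain SNE $u_j$ that converge uniformly to an equivariant Lipschitz map $u$.

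A homotopy relative to $M\setminus U$ lifts to $X$. So every competitor lifts to a $\rho$-equivariant Lipschitz map $v$ that equals $u$ outside the preimage of $U$. The functions $\ell$, $w_j$, $\Psi$ and $\psi$ from the proofs of Theorems~\ref{thm:main} and~\ref{thm:local} are $\Gamma$-invariant, and the deviation $u^\tau$ is equivariant. Those proofs therefore apply with sums taken over orbits and compactness understood modulo $\Gamma$. They give $\sup_ULu\le\sup_ULv$.
\qed\end{proof}

\end{document}
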